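\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}
\newtheorem{problem}{Problem}
\def\C{{\mathbb C}}
\def\e{\varepsilon}
\def\p{\partial}
\def\db{\bar\partial}
\def\ov{\overline}
\def\Lv{{\mathcal L}}
\def\Oi{{\mathcal O}^\infty}
\def\Tp{{\mathcal T}}
\def\dv{\operatorname{div}}

\begin{document}

\title[Bergman kernels and the Diederich--Forn\ae ss index]
{Parameter dependence of the Bergman kernels and the Diederich--Forn\ae ss index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_t$ be the Bergman kernels of a family of bounded pseudoconvex domains.
When the exhaustion functions in B.-Y. Chen's H\"older continuity theorem are
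$\eta$-th powers of $C^2$ defining functions, we raise the order from $\alpha$
to any number below $\alpha/\max\{\eta,1-\eta\}$. For a smooth family with
Diederich--Forn\ae ss index $\eta$, we prove that $K_t$ is $C^\beta$ in $t$ for
all $\beta<\eta/(1-\eta)$. Worm domains show that this is optimal up to a factor
$2$ when $\eta<1/3$. As an application, index one implies exact regularity of
the Bergman projection in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Consider bounded pseudoconvex domains $\Omega_t\subset\C^n$ depending on a real
parameter. Write $K_t(z,w)$ for their Bergman kernels and $K_t(w)=K_t(w,w)$. For
a smooth family of strongly pseudoconvex domains, $K_t$ is smooth in $t$ by
Hamilton \cite{Hamilton} and Greene--Krantz \cite{GK}. Upadrashta \cite{Upad}
recently reached the same conclusion from a uniform compactness estimate for the
$\db$-Neumann problem. Without such an estimate, the known results are expressed
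through the following notion of B.-Y. Chen \cite{Chen}.

\begin{definition}
Let $\rho_t$ be negative exhaustion functions of $\Omega_t$, $-1<t<1$,
continuous in $(z,t)$. The family is $\rho_t$-H\"older continuous of order
$\alpha$ if to every $\gamma>0$ there correspond $b,c>0$ with
$$
\{-\rho_t>b|t-t'|^\alpha\}\subset\{-\rho_{t'}>\gamma|t-t'|^\alpha\}
\quad\text{whenever } |t-t'|\le c .
$$
\end{definition}

The main theorem of \cite{Chen} says that if, in addition, the $\rho_t$ are
plurisubharmonic (psh), then $K_t$ is H\"older continuous of every order
$\beta<\alpha$. Chen has since attained $\beta=\alpha$
\cite[Proposition 3.4.11]{ChenLectures}. The main application in \cite{Chen} is
to domains with $C^2$ boundary, where $\rho_t$ is a Diederich--Forn\ae ss
exhaustion \cite{DF}. We show that in this situation the order $\alpha$ can be
exceeded.

\begin{definition}
A defining function $r\in C^2(\C^n)$ of a domain $\Omega=\{r<0\}$ is
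$A$-regular if
$$
\Omega\subset\{|z|<A\},\qquad \|r\|_{C^2(\C^n)}\le A,\qquad |r|+|\nabla r|\ge 1/A .
$$
It has exponent $\eta\in(0,1]$ if $-(-r)^\eta$ is psh on $\Omega$. If
$\p\Omega$ is smooth, the Diederich--Forn\ae ss index $\eta(\Omega)$ is the
supremum of the exponents of smooth defining functions.
\end{definition}

Every $C^2$ defining function of a bounded domain becomes $A$-regular for some
$A$ after a modification away from $\ov\Omega$. We read $\eta/(1-\eta)$ as
$\infty$ when $\eta=1$. Regularity in $t$ is always meant locally uniformly in
$(t,z,w)$.

\begin{theorem}\label{th:main}
Let $r_t$, $-1<t<1$, be $A$-regular defining functions of $\Omega_t$ with
exponent $\eta$, and put $\rho_t=-(-r_t)^\eta$. Suppose that $\Omega_t$ is
$\rho_t$-H\"older continuous of order $\alpha$.
\begin{enumerate}
\item If $\eta\le1/2$, then $K_t(z,w)$ is H\"older continuous in $t$ of every
order $\beta<\alpha/(1-\eta)$.
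\item If $\eta>1/2$, then $K_t(z,w)$ is H\"older continuous in $t$ of order
$\alpha/\eta$.
\end{enumerate}
\end{theorem}

For example, if $r_t$ is Lipschitz in $t$, then $\alpha=\eta$ and
\cite{ChenLectures} gives the order $\eta$. We obtain every order below
$\eta/(1-\eta)$ if $\eta\le 1/2$, and Lipschitz continuity if $\eta>1/2$.

\begin{remark}
The discs of radius $1+|t|^{\alpha/\eta}$, $\alpha\le\eta$, show that $(2)$ is
optimal. With $\eta=1$ they also show that no order above $\alpha$ is possible
without some further hypothesis on $\rho_t$.
\end{remark}

The gain continues past Lipschitz continuity. We call $\{\Omega_t:t\in I\}$ a
smooth family if it has defining functions $r_t(z)$ which are $C^\infty$ in
$(t,z)$ and $A$-regular locally uniformly in $t$. The interval $I$ may contain
its endpoints.

\begin{theorem}\label{th:smooth}
Let $\{\Omega_t:t\in I\}$ be a smooth family of bounded pseudoconvex domains,
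$t_0\in I$ and $\eta=\eta(\Omega_{t_0})$. For every $0<\beta<\eta/(1-\eta)$,
$K_t(z,w)$ is of class $C^\beta$ in $t$ near $t_0$.
\end{theorem}

\begin{corollary}
If $\eta(\Omega_t)=1$ for all $t$, then $K_t(z,w)$ is $C^\infty$ in $t$.
\end{corollary}

By \cite{FH}, this applies whenever each $\Omega_t$ has a defining function
which is psh on the boundary. Analytic discs in the boundary are allowed. In the
opposite direction, we have

\begin{theorem}\label{th:worm}
For every $0<\eta<1/3$ there are a smooth family $\{\Omega_t:0\le t<1\}$ of
bounded pseudoconvex domains in $\C^2$ with $\eta(\Omega_0)=\eta$ and a point
$w\in\Omega_0$ such that
$$
\limsup_{t\to0}\ t^{-\beta}|K_t(w)-K_0(w)|=\infty
\quad\text{for all } \beta>\frac{2\eta}{1-\eta}.
$$
\end{theorem}

Thus no positive H\"older order is valid for all smooth pseudoconvex families.
Replacing $t$ by $t^2$ gives the same conclusion over $(-1,1)$.

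The estimate behind Theorems \ref{th:main} and \ref{th:smooth} also applies to
a single domain.

\begin{theorem}\label{th:Sobolev}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain and
$\eta=\eta(\Omega)$. The Bergman projection on functions is bounded on the
Sobolev space $W^s(\Omega)$ for $0\le s<\frac{\eta}{2(1-\eta)}$. In particular,
it is bounded for all $s\ge0$ if $\eta=1$.
\end{theorem}

Berndtsson--Charpentier \cite{BC} obtained the range $s<\eta/2$. For index one,
regularity was proved by Kohn \cite{Kohn} and Harrington \cite{Harrington} under
growth conditions on the defining functions. Liu--Straube \cite{LS}, who also
treat forms, proved it when the Levi eigenvalues are comparable, hence in
$\C^2$. To our knowledge the general case was open.

The proofs apply H\"ormander's estimate with weight $(-r)^{2s}$ to a normal
derivative of fractional order $2s$ of a holomorphic function. We use three
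known ideas. Complex tangential derivatives are harmless, and the commutator of
$\db$ with a transversal field is governed by D'Angelo's form; this is the
vector field method of Boas--Straube \cite{BS} (see also \cite{LS}). The ratio
$\eta/(1-\eta)$ measures the size of that form, as in the formulas for the index
by Liu \cite{Liu} and Yum \cite{Yum}. Derivatives are traded for powers of $r$
by Bell's integration by parts \cite{Bell}. Theorem \ref{th:worm} uses the model
of Kiselman \cite{Kiselman} and Barrett \cite{Barrett}, and follows Christ
\cite{Christ} in playing an a priori estimate against Barrett's obstruction.

\section{Weighted estimates for holomorphic functions}

In this section $r$ is smooth and $A$-regular. Constants $C$ depend only on $n$,
$A$ and the exponents involved. Constants $C'$ may also depend on bounds for
finitely many higher derivatives of the data. Let $\Oi$ be the space of
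holomorphic functions in $C^\infty(\ov\Omega)$. Put $\delta=-r$, which is
comparable to the boundary distance, and
$$
\p_j=\frac{\p}{\p z_j},\quad \delta_j=\p_j\delta,\quad
\|f\|_p^2=\int_\Omega|f|^2\delta^p,\quad D_kh=\sum_{|\gamma|\le k}|\p^\gamma h| .
$$
Let $\chi_0$ be a cut-off function equal to $1$ on $[0,\frac1{4A}]$ and to $0$
on $[\frac1{2A},\infty)$. Define
$$
\nu=\sum\nu^j\p_j,\qquad \nu^j=\frac{\chi_0(|r|)\,\ov{\delta_j}}{\sum_k|\delta_k|^2},
\qquad Z_j=\p_j-\delta_j\nu .
$$
These fields have $C^1$ norm at most $C$. Near $\p\Omega$ we have $\nu\delta=1$
and $Z_j\delta=0$, and $|\nu\delta-1|+|Z_j\delta|\le C\delta$ on $\Omega$. By
Taylor's formula there is $u_0=u_0(n,A)>0$ such that, for $0\le u\le u_0$, the
map $\Phi_u(z)=z+u\nu(z)$ is a diffeomorphism of $\C^n$ with Jacobian at least
$1/2$, and
$$
\delta\circ\Phi_u\asymp\delta+u\quad\text{on }\Omega .
$$
Fix a cut-off function $\chi$ on $[0,\infty)$, equal to $1$ near $0$ and
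supported in $[0,u_0)$. For $F\ge0$ and $\theta\ge1$ put
$$
M_\theta F=\int_0^{u_0}(\delta+u)^{\theta-1}F\circ\Phi_u\,du .
$$

\begin{lemma}\label{lm:Hardy}
For $p>0$ and $f\in\Oi$,
$$
\|M_\theta F\|_p\le C\|F\|_{p+2\theta},\qquad
\|f\|_p\asymp\|D_1f\|_{p+2},\qquad \|Z_jf\|_{p+1}\le C\|f\|_p .
$$
\end{lemma}

\begin{proof}
Since $\int_0^\infty(\delta+u)^{-1-p}du=\delta^{-p}/p$, the Schwarz inequality
gives
$$
\delta^p(M_\theta F)^2\le C\int_0^{u_0}(\delta^{p+2\theta-1}F^2)\circ\Phi_u\,du .
$$
Integrate over $\Omega$, change variables and use
$\Phi_u(\Omega)\subset\{\delta\ge u/C\}$. This proves the first estimate. The
second follows from Cauchy's estimates in one direction, and from
$|f|=|\int\p_u(\chi(u) f\circ\Phi_u)\,du|\le CM_1(D_1f)$ in the other. Finally,
$|Z_j(\ov{Z_jf})|\le CD_1f$ because $f$ is holomorphic. Integration by parts
then gives
$$
\|Z_jf\|_{p+1}^2\le C\int_\Omega\delta^{p+1}|f|D_1f\le C\|f\|_p\|D_1f\|_{p+2}
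\le C\|f\|_p^2 .
$$
\end{proof}

For $\sigma\in{\mathbb R}$ and $h\in\Oi$ set
$$
N_\sigma(h)=\|D_kh\|_{2k-2\sigma},\qquad
N^*_\sigma(h)=\sup\Big\{\Big|\int_\Omega h\bar g\Big|:g\in\Oi,\ N_{-\sigma}(g)\le1\Big\},
$$
where $k$ is the least nonnegative integer exceeding $\sigma$. In particular
$N_{-\sigma}(g)=\|g\|_{2\sigma}$ for $\sigma>0$. By Lemma \ref{lm:Hardy}, any
larger $k$ gives an equivalent norm. Hence
$N_\sigma(\p^\gamma h)\le CN_{\sigma+|\gamma|}(h)$. Using one $k$ for all
indices, we also see that for $\sigma'<\sigma$, any $\sigma''$ and any
$\kappa>0$,
\begin{equation}\label{eq:interp}
N_{\sigma'}\le CN_\sigma,\qquad N_{\sigma'}\le\kappa N_\sigma+C_\kappa N_{\sigma''}.
\end{equation}

Let $f\in C^\infty(\ov\Omega)$ and $g\in\Oi$. As $\nu\bar g=0$, the divergence
theorem gives
\begin{equation}\label{eq:Bell}
\int_\Omega\delta^kf\bar g=\frac1{k+1}\int_\Omega\delta^{k+1}(-\nu f+b_kf)\bar g,
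\qquad k=0,1,\dots,
\end{equation}
where $b_k=(k+1)(1-\nu\delta)/\delta-\dv\nu$ is smooth and $|b_k|\le C$. By
iteration,
\begin{equation}\label{eq:Bell2}
\Big|\int_\Omega f\bar g\Big|\le C'\int_\Omega\delta^m|g|\sum_{k\le m}|\nabla^kf| .
\end{equation}
Take $f=bh$ with $b$ smooth, and exchange the roles of $h$ and $g$ if
$\sigma<0$. We get
\begin{equation}\label{eq:pairing}
\Big|\int_\Omega bh\bar g\Big|\le C'N_\sigma(h)N_{-\sigma}(g),\qquad\sigma\ne0 .
\end{equation}

We now define the fractional derivative. Fix $\sigma>0$, put $\tau=2\sigma$,
choose an integer $m\ge\tau+2$ and put $\theta=m-\tau$. For $h\in\Oi$ let
$$
H(z,u)=\p_u^m[h(\Phi_uz)]=\sum_{|\gamma|=m}\frac{m!}{\gamma!}\nu(z)^\gamma(\p^\gamma h)(\Phi_uz),
$$
$$
Th=\int_0^{u_0}\chi(u)u^{\theta-1}H(\cdot,u)\,du .
$$
Let $a=\sum a_k\,d\bar z_k=\sum_j\delta_j\,\db\nu^j$. On complex tangential
vectors this is the $(0,1)$-part of D'Angelo's form.

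\begin{lemma}\label{lm:T}
There is a constant $c=c(\tau,m)$ such that, for $h,g\in\Oi$,
\begin{enumerate}
\item $\|Th\|_p\le CN_{\tau-p/2}(h)$ for $p>0$;
\item $\|\db Th-\tau(Th)a\|_\tau\le CN_{\sigma-1/2}(h)$;
\item $|\int_\Omega\delta^\tau(Th)\bar g-c\int_\Omega h\bar g|\le C'N_{\sigma-1}(h)\|g\|_\tau$;
\item $N_\sigma(h)\le C\|Th\|_\tau+CN_{\sigma-1/2}(h)$.
\end{enumerate}
If $\sigma<1$, then $C'$ may be replaced by $C$.
\end{lemma}

\begin{proof}
Part (1) follows from $|Th|\le CM_\theta(D_mh)$ and Lemma \ref{lm:Hardy}.

For (2), put $S_i=\sum_j\sum_{|\gamma|=i}|Z_j\p^\gamma h|+\delta D_{i+1}h$. Lemma
\ref{lm:Hardy} gives $\|S_i\|_{p+1}\le C\|D_ih\|_p$ for $p>0$, so that
\begin{equation}\label{eq:S}
\|S_{m-1}+\delta S_m\|_{2m-\tau}\le CN_{\sigma-1/2}(h).
\end{equation}
Define $Y_j$ by
$$
(\p_jh)(\Phi_uz)=\delta_j(z)\,\p_u[h(\Phi_uz)]+Y_j(z,u).
$$
Thus $Y_j$ is the value at $\Phi_uz$ of $Z_jh$, with the coefficients of $Z_j$
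frozen at $z$. Freezing changes the coefficients by
$O(u)=O(\delta\circ\Phi_u)$, so $|\p_u^iY_j|\le CS_i\circ\Phi_u$. Since $h$ is
holomorphic,
$$
\db(h\circ\Phi_u)=u\sum_j(\p_jh)\circ\Phi_u\;\db\nu^j
=u\,\p_u(h\circ\Phi_u)\,a+u\sum_jY_j\,\db\nu^j .
$$
Apply $\p_u^m$:
$$
\db H=(u\p_uH+mH)\,a+\sum_j(u\p_u^mY_j+m\p_u^{m-1}Y_j)\,\db\nu^j .
$$
Multiply by $\chi u^{\theta-1}$ and integrate in $u$. We have
$\int\chi u^\theta\p_uH\,du=-\theta\,Th-\int\chi'u^\theta H\,du$ and
$m-\theta=\tau$. Therefore
$$
|\db Th-\tau(Th)a|\le CM_\theta(S_{m-1}+\delta S_m).
$$
Since $\tau+2\theta=2m-\tau$, (2) follows from Lemma \ref{lm:Hardy} and
\eqref{eq:S}.

Parts (3) and (4) come from one identity. For $p>0$ and $y,u\ge0$ let
$$
V(y,u)=\int_0^yx^p(u+y-x)^{\theta-1}dx .
$$
Then $V_y-V_u=y^pu^{\theta-1}$ and $V(y,0)=B_py^{p+\theta}$ with $B_p>0$.
Moreover, $V$ and $yV_y$ lie between $0$ and $y^{p+1}(y+u)^{\theta-1}$. For
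$G\in C^\infty(\ov\Omega)$, the function $E=\chi(u)V(\delta,u)H\bar G$ vanishes
on $\p\Omega$ and at $u=u_0$. Hence
$$
\int_\Omega\int_0^{u_0}(\nu-\p_u+\dv\nu)E\,du=\int_\Omega E(\cdot,0).
$$
The chain rule gives $|(\nu-\p_u)H|\le C(D_mh+\delta D_{m+1}h)\circ\Phi_u$.
Write $H_0=H(\cdot,0)$ and $\tilde G=|G|+|\bar\nu G|$. Expanding the left side
and using $|\nu\delta-1|\le C\delta$, we obtain
\begin{align}
\Big|\int_\Omega\delta^p(Th)\bar G-B_p\int_\Omega\delta^{p+\theta}H_0\bar G\Big|
&\le C\int_\Omega\delta^{p+1}\tilde G\,M_\theta(D_mh+\delta D_{m+1}h)\notag\\
&\le CN_{\sigma-1}(h)\|\tilde G\|_{2p-\tau}.\label{eq:transfer}
\end{align}
In the last step the factor $M_\theta(\cdots)$ was estimated in
$\|\cdot\|_{\tau+2}$.

Take $p=\tau$ and $G=g$. To prove (3) it remains to check that
$$
\Big|\int_\Omega h\bar g-\frac{(-1)^m}{m!}\int_\Omega\delta^mH_0\bar g\Big|
\le C'N_{\sigma-1}(h)\|g\|_\tau .
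$$
Applying \eqref{eq:Bell} $m$ times bounds the left side by
$C'\int\delta^m|g|D_{m-1}h$, which suffices. If $\sigma<1$, apply
\eqref{eq:Bell} instead to each $f_k=\p_u^k(h\circ\Phi_u)|_{u=0}$, $0\le k<m$.
As $|\nu f_k-f_{k+1}|\le CD_kh$, the error at each step is at most
$C\|D_kh\|_{2k+2-\tau}\|g\|_\tau\le CN_{\sigma-1}(h)\|g\|_\tau$.

Next take $p=m$ and $G=H_0$ in \eqref{eq:transfer}. Here $\tilde G\le CD_mh$, so
$$
\|H_0\|_{2m-\tau}^2\le CN_\sigma(h)\big(\|Th\|_\tau+N_{\sigma-1}(h)\big).
$$
Expanding products of the $\p_j=\delta_j\nu+Z_j$ with frozen coefficients gives
$D_mh\le C(|H_0|+S_{m-1}+D_{m-1}h)$. Thus
$N_\sigma(h)\le C\|H_0\|_{2m-\tau}+CN_{\sigma-1/2}(h)$ by \eqref{eq:S}. Square
this, insert the previous bound and divide by $N_\sigma(h)$ to get (4).
\end{proof}

\section{The basic estimate}

We use the following theorem of Hamilton (\cite{Hamilton}; see also \cite{GK}
and \cite[\S\,4.1]{Wang}). Let $\Omega_\lambda$ be a smooth family of strongly
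pseudoconvex domains, depending on finitely many real parameters, with Bergman
projections $P_\lambda$. If $f\in C^\infty(\C^n)$, then $P_\lambda f(z)$ is
smooth in $(\lambda,z)$ for $z\in\ov\Omega_\lambda$. Taking for $f$ a radial
bump function at $w$, we see that the same holds for $K_\lambda(z,w)$.

We also need two standard density properties of a strongly pseudoconvex
$\Omega$. Let $\tilde r$ be a strictly psh defining function. First,
${\mathcal O}(\ov\Omega)$ is dense in $\Oi$, by Hamilton's theorem for
$\{\tilde r<\lambda\}$. Second, it is dense in
$A^2_\tau=\{g\in{\mathcal O}(\Omega):\|g\|_\tau<\infty\}$ for $\tau>0$. Indeed,
patching local inward translates of $g$ gives functions $g_j$, smooth near
$\ov\Omega$, with $\|g_j-g\|_\tau+\|\db g_j\|_\tau\to0$. One corrects $g_j$ by
H\"ormander's theorem on $\{\tilde r<\lambda_j\}$ with weight
$(\lambda_j-\tilde r)^\tau$, where $\lambda_j>0$ is small.

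For $X,Y\in\C^n$ put
$$
\Lv(X,Y)=\sum r_{j\bar k}X^j\ov{Y^k},\qquad X\delta=\sum\delta_jX^j,\qquad
\ell(X)=X\delta/\delta .
$$
The complex Hessian of $-\log\delta$ is
$\Theta(X,Y)=\Lv(X,Y)/\delta+\ell(X)\ov{\ell(Y)}$. For $0<\eta<1$ and $\e\ge0$
consider the condition
\begin{equation}\tag{$*_\e$}
\Lv(X,X)+(1-\eta)\frac{|X\delta|^2}{\delta+\e}\ge\frac{\delta+\e}{A}|X|^2
\quad\text{on }\Omega\times\C^n .
\end{equation}
If $r$ satisfies $(*_0)$, then $r+\e$ satisfies $(*_\e)$ on $\{r<-\e\}$. For
$\e>0$ the condition implies strong pseudoconvexity.

\begin{proposition}\label{prop:basic}
Let $r$ be smooth and $A$-regular and satisfy $(*_\e)$ with $0<\e\le1$. Let
$0<2s<\eta/(1-\eta)$ and $\sigma\ge s$. Then for $h\in\Oi$,
\begin{gather}
N_s(h)\le C'N_s^*(h),\qquad N_{-s}(h)\le C'N_{-s}^*(h),\label{eq:basic1}\\
N_\sigma(h)\le C'N^*_\sigma(h)+C'\e^{s-\sigma}N_s(h).\label{eq:basic2}
\end{gather}
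The constants do not depend on $\e$. If $\sigma<1$, then $C'$ may be replaced by
$C$.
\end{proposition}

\begin{proof}
Condition $(*_\e)$ gives
$$
\Theta(X,X)\ge\frac{|X|^2}A+\frac{\eta\delta+\e}{\delta+\e}|\ell(X)|^2 .
$$
Hence the vector $v$ defined by $\Theta(\cdot,v)=\ell$ satisfies
$\Theta(v,v)\le(\delta+\e)/(\eta\delta+\e)$. On $\{\delta<\frac1{4A}\}$,
differentiation of $\nu\delta=1$ gives $a_k=\sum_jr_{j\bar k}\nu^j$. There we
also have $\ell(\delta\nu)=1$, so
$$
\sum a_k\ov{X^k}=\Lv(\nu,X)=\Theta(\delta\nu-v,X).
$$
It follows that
$$
|a|_\Theta^2=\Theta(\delta\nu-v,\delta\nu-v)=\Theta(v,v)-1+\delta\Lv(\nu,\nu).
$$
The term $-1$ is the source of the gain from $\eta$ to $\eta/(1-\eta)$. On the
rest of $\Omega$ we have $|a|_\Theta\le C$. Thus, on all of $\Omega$,
$$
|a|_\Theta^2\le\omega^2+C\delta,\qquad
\omega^2:=\frac{(1-\eta)\delta}{\eta\delta+\e}\le\min\Big\{\frac{1-\eta}\eta,\frac\delta\e\Big\}.
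$$

Let $T$ correspond to $\tau=2\sigma$, and let $g$ be the orthogonal projection
of $Th$ onto $A^2_\tau$. H\"ormander's estimate for the minimal solution with
weight $-\tau\log\delta$ (see \cite[Chapter VIII]{Demailly}) reads
$$
\|Th-g\|_\tau^2\le\frac1\tau\int_\Omega|\db Th|_\Theta^2\,\delta^\tau .
$$
By Lemma \ref{lm:T}(2), and (1) with $p=\tau+1$, this gives
$$
\|Th-g\|_\tau\le\sqrt\tau\,\|\omega Th\|_\tau+CN_{\sigma-1/2}(h).
$$
By Lemma \ref{lm:T}(3) and the density of $\Oi$ in $A^2_\tau$, we have
$\|g\|_\tau\le CN_\sigma^*(h)+C'N_{\sigma-1}(h)$. Therefore
\begin{equation}\label{eq:absorb}
\|Th\|_\tau\le\sqrt\tau\,\|\omega Th\|_\tau+CN^*_\sigma(h)+C'N_{\sigma-1/2}(h).
\end{equation}

Take first $\sigma=s$. Then $\tau\omega^2\le2s(1-\eta)/\eta<1$, so the first
term on the right can be absorbed. Lemma \ref{lm:T}(4) and \eqref{eq:interp}
give $N_s(h)\le C'N_s^*(h)+C'N_{-s}(h)$. Since
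$$
N_{-s}(h)^2\le C\|h\|_0^2\le CN_s^*(h)N_{-s}(h),
$$
the first inequality of \eqref{eq:basic1} follows.

For $f\in C_0^\infty(\Omega)$, the Bergman projection $Pf$ lies in $\Oi$, and
$N_s^*(Pf)\le\|f\|_{-2s}$. Hence
$$
\Big|\int_\Omega h\bar f\Big|=\Big|\int_\Omega h\,\ov{Pf}\Big|
\le N_{-s}^*(h)N_s(Pf)\le C'N^*_{-s}(h)\|f\|_{-2s}.
$$
The supremum over $f$ gives the second inequality.

Finally let $\sigma>s$. Where $\delta\le\e/(4\tau)$ we have
$\sqrt\tau\,\omega\le1/2$. Elsewhere
$\sqrt\tau\,\omega\le C(\delta/\e)^{\sigma-s}$. By Lemma \ref{lm:T}(1) with
$p=\tau+2(\sigma-s)$,
$$
\sqrt\tau\,\|\omega Th\|_\tau\le\tfrac12\|Th\|_\tau+C\e^{s-\sigma}N_s(h).
$$
Now \eqref{eq:basic2} follows from \eqref{eq:absorb}, Lemma \ref{lm:T}(4) and
\eqref{eq:interp}.
\end{proof}

Suppose $\delta(w)\ge d>0$. The reproducing property and the mean value
inequality bound $N^*_s$ and $N^*_\sigma$ of $K_\Omega(\cdot,w)$. Thus, with
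constants that also depend on $d$,
\begin{equation}\label{eq:kernel}
N_\sigma(K_\Omega(\cdot,w))\le C'\e^{s-\sigma},\qquad\sigma\ge s .
\end{equation}
Again $C'$ may be replaced by $C$ if $\sigma<1$.

\section{Proof of Theorem \ref{th:main}}

\begin{lemma}\label{lm:strict}
Let $r$ be $A$-regular with exponent $\eta_0$, and let $0<\eta<\eta_0$. After
multiplication by a positive smooth function, $r$ is $A_1$-regular and satisfies
$(*_0)$ with the constants $\eta$ and $A_1$. The factor and $A_1$ depend only on
$n,A,\eta,\eta_0$.
\end{lemma}

\begin{proof}
The hypothesis says $\Theta(X,X)\ge\eta_0|\ell(X)|^2$, while $(*_0)$ says
$\Theta(X,X)\ge\eta|\ell(X)|^2+|X|^2/A_1$. Use a factor equal to
$e^{-\kappa|z|^2}$ for $|z|\le A$ and constant near infinity. It adds
$\kappa|X|^2$ to $\Theta$, and the new form $\tilde\ell$ satisfies
$\eta|\tilde\ell(X)|^2\le\eta_0|\ell(X)|^2+C\kappa^2|X|^2$. Take $\kappa$ small.
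\end{proof}

Let $K^\e$ be the Bergman kernel of $\{r<-\e\}$. By Ramadanov's theorem on
increasing unions, $K^\e\to K_\Omega$ locally uniformly as $\e\to0$.

\begin{proposition}\label{prop:rate}
Let $r$ be $A$-regular with exponent $\eta$. Let $0<\beta\le1$,
$\beta<\eta/(1-\eta)$ and $d>0$. There are $C,\e_0>0$, depending only on
$n,A,\eta,\beta,d$, such that
$$
0\le K^\e(w)-K_\Omega(w)\le C\e^\beta\quad\text{if } r(w)\le-d,\ 0<\e\le\e_0 .
$$
\end{proposition}

\begin{proof}
By Lemma \ref{lm:strict} and the monotonicity of the kernel, we may decrease
$\eta$ slightly and assume $(*_0)$. Let $0<\e_1<\e$. Choose a mollification $r'$
of $r$ with $|r'-r|<\e_1$. If it is fine enough, then for
$2\e_1\le\lambda\le2\e$ the function $r'+\lambda$ is $4A$-regular and satisfies
$(*_\lambda)$ with $4A$ in place of $A$. Let $k_\lambda$ be the Bergman kernel
of $U_\lambda=\{r'<-\lambda\}$, and put $h=k_\lambda(\cdot,w)$.

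Differentiating $k_\lambda(w)=\int_{U_\lambda}|h|^2$ and using the reproducing
property gives Hadamard's formula (cf. \cite{Wang})
$$
\frac{d}{d\lambda}k_\lambda(w)=\int_{\p U_\lambda}\frac{|h|^2}{|\nabla r'|}\,dS .
$$
By Green's formula and \eqref{eq:kernel} with $s=\beta/2$ and $\sigma=1/2$,
\begin{align*}
\int_{\p U_\lambda}|h|^2|\nabla r'|\,dS
&=\int_{U_\lambda}\big(|h|^2\Delta r'-(r'+\lambda)\Delta|h|^2\big)\\
&\le Ck_\lambda(w)+CN_{1/2}(h)^2\le C\lambda^{\beta-1}.
\end{align*}
As $\sigma<1$, the constant does not depend on the mollification. Therefore
$$
K^\e(w)\le k_{2\e}(w)\le k_{2\e_1}(w)+C\e^\beta\le K^{3\e_1}(w)+C\e^\beta .
$$
Let $\e_1\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $S\subset\Omega_{t_0}$ be compact and let $t,t'$ be close to $t_0$. Then
$r_t,r_{t'}\le-d<0$ on $S$. By hypothesis, $U=\Omega_t\cap\Omega_{t'}$ contains
$\{r_t<-\e\}$ and $\{r_{t'}<-\e\}$ for $\e=(b|t-t'|^\alpha)^{1/\eta}$. So
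Proposition \ref{prop:rate} gives $K_U(w)-K_t(w)\le C\e^\beta$ on $S$.

Restriction to $U$ decreases $L^2$ norms, so $K_U-K_t$ is a positive
semidefinite kernel on $U$ \cite{Aronszajn}. Thus for $z,w\in S$,
$$
|K_U(z,w)-K_t(z,w)|^2\le(K_U(z)-K_t(z))(K_U(w)-K_t(w))\le C\e^{2\beta}.
$$
The same holds for $t'$, whence
$|K_t(z,w)-K_{t'}(z,w)|\le{\rm const}\,|t-t'|^{\alpha\beta/\eta}$. We may take
$\beta=1$ if $\eta>1/2$, and any $\beta<\eta/(1-\eta)$ otherwise.
\end{proof}

\section{Proof of Theorem \ref{th:smooth}}

We first show that $(*_0)$ persists under pseudoconvex deformations. This is
close in spirit to the boundary formulas of \cite{Liu,Yum}.

\begin{lemma}\label{lm:stable}
Let $0<\eta<\eta(\Omega_{t_0})$. The defining functions $r_t$ of the smooth
family can be chosen to satisfy $(*_0)$, with this $\eta$ and a fixed $A$, for
all $t$ near $t_0$.
\end{lemma}

\begin{proof}
Put $Q_t(X)=\Theta(X,X)-\eta|\ell(X)|^2$, computed from $r_t$. Apply Lemma
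\ref{lm:strict} with an exponent between $\eta$ and $\eta(\Omega_{t_0})$. After
multiplying all $r_t$ by one positive function, we may assume that
\begin{equation}\label{eq:Q}
Q_{t_0}(X)\ge2\kappa(|X|^2+|\ell(X)|^2)\quad\text{on }\Omega_{t_0}
\end{equation}
for some $\kappa>0$. We claim that for $t$ near $t_0$ the same holds with
$\kappa$ in place of $2\kappa$.

If not, there are $t_k\to t_0$, points $z_k\in\Omega_{t_k}$ tending to some $p$,
and vectors $X_k\to X$ such that, at $z_k$,
$$
\ell(X_k)\to\lambda,\qquad|X|^2+|\lambda|^2=1,\qquad Q_{t_k}(X_k)\le\kappa .
$$
By \eqref{eq:Q} and continuity, $p\in\p\Omega_{t_0}$. Hence $X$ is complex
tangent at $p$.

For $z$ near $p$ and $Y\in\C^n$ put $Y'=Y-(Y\delta)\nu$ and
$\Lambda(t,z,Y)=\Lv(Y',Y')$. Let $\pi_tz$ be the point of $\p\Omega_t$ nearest
to $z$. The smooth function $\Lambda(t,z,Y)-\Lambda(t,\pi_tz,Y)$ vanishes where
$\delta=0$, so it is divisible by $\delta$. Consequently, for $\mu\in\C$,
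$$
Q_t(Y'+\mu\delta\nu)=\Lambda(t,\pi_tz,Y)/\delta+R(t,z,Y,\mu),
$$
where $R$ is continuous up to the boundary. The first term is nonnegative by
pseudoconvexity. Since $X_k=X_k'+\ell(X_k)\delta\nu$, we conclude that
$$
\Lambda(t_0,p,X)=0,\qquad R(t_0,p,X,\lambda)\le\kappa .
$$
Now let $z\to p$ along the inner normal of $\Omega_{t_0}$. Then
$Q_{t_0}(X'+\lambda\delta\nu)\to R(t_0,p,X,\lambda)\le\kappa$, which contradicts
\eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
Decrease $\eta$ slightly, and choose $s$ with $\beta<2s<\eta/(1-\eta)$ and
$2s\notin{\mathbb Z}$. Let $k$ be the least integer above $2s$, and put
$\sigma=k-s$. Then $\sigma>s$, $\sigma\notin{\mathbb Z}$, and
\begin{equation}\label{eq:range}
0<|\sigma-j|\le s\qquad(1\le j\le k).
\end{equation}
Take $r_t$ from Lemma \ref{lm:stable}. For $\lambda=(t,\e)$ with $t$ near $t_0$
and $\e>0$ small, let $r_\lambda=r_t+\e$ and $\Omega_\lambda=\{r_\lambda<0\}$.
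Proposition \ref{prop:basic} holds on these domains with uniform constants. Let
$w$ lie in a compact set $S\subset\Omega_{t_0}$. By Hamilton's theorem,
$h_\gamma=\p_\lambda^\gamma K_\lambda(\cdot,w)$ belongs to $\Oi$ on
$\Omega_\lambda$. We claim that
\begin{equation}\label{eq:induction}
N_{\sigma-|\gamma|}(h_\gamma)\le C'\e^{s-\sigma},\qquad|\gamma|\le k .
\end{equation}

For $\gamma=0$ this is \eqref{eq:kernel}. For $F$ smooth up to the boundary,
$$
\p_{\lambda_i}\int_{\Omega_\lambda}F=\int_{\Omega_\lambda}\big(\p_{\lambda_i}F+\dv(FV_i)\big),
\qquad
V_i=-\chi_0(|r_\lambda|)\frac{(\p_{\lambda_i}r_\lambda)\nabla r_\lambda}{|\nabla r_\lambda|^2}.
$$
Each derivative of $V_i$ is bounded uniformly in $\lambda$. Fix $\lambda$ and
$g\in{\mathcal O}(\ov\Omega_\lambda)$. The identity
$\int_{\Omega_\lambda}h_0\bar g=\ov{g(w)}$ holds for all nearby parameters.
Applying $\p^\gamma_\lambda$ with $\gamma\neq0$ expresses $\int h_\gamma\bar g$
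as a finite sum of terms
$$
\int_{\Omega_\lambda}b\,(\p^\mu h_{\gamma'})\,\ov{\p^{\mu'}g},\qquad
|\gamma'|<|\gamma|,\quad|\mu|+|\mu'|\le|\gamma|-|\gamma'|,
$$
with uniformly smooth coefficients $b$. By \eqref{eq:pairing} with the nonzero
index $\sigma-|\gamma'|-|\mu|$, each term is at most
$C'N_{\sigma-|\gamma'|}(h_{\gamma'})N_{|\gamma|-\sigma}(g)$. By induction and the
density of ${\mathcal O}(\ov\Omega_\lambda)$ in $\Oi$, we get
$N^*_{\sigma-|\gamma|}(h_\gamma)\le C'\e^{s-\sigma}$. In view of
\eqref{eq:range}, estimate \eqref{eq:basic1} now gives \eqref{eq:induction}.

Put $\vartheta=2s-k+1\in(0,1)$. By \eqref{eq:induction} and the mean value
inequality,
$$
|\p^\gamma_\lambda K_\lambda(z,w)|\le C'\e^{\vartheta-1},\qquad z,w\in S,\ |\gamma|\le k .
$$
For $j\le k-1$, the function $F_j(t,\e)=\p_t^jK_{(t,\e)}(z,w)$ therefore has
gradient $O(\e^{\vartheta-1})$. So it converges uniformly as $\e\to0$. Since
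$F_0\to K_t(z,w)$, the limit is $\p_t^jK_t(z,w)$. Integrate the gradient along
the polygon with vertices $(t,0)$, $(t,|t-t'|)$, $(t',|t-t'|)$, $(t',0)$. This
gives
$$
|\p_t^{k-1}K_t(z,w)-\p_t^{k-1}K_{t'}(z,w)|\le C'|t-t'|^\vartheta .
$$
Thus $K_t(z,w)$ is of class $C^{2s}$ in $t$.
\end{proof}

\section{Application to the Bergman projection}

\begin{proof}[Proof of Theorem \ref{th:Sobolev}]
We may assume $s>0$. Decrease $\eta$ slightly, keeping $2s<\eta/(1-\eta)$, and
choose a smooth $r$ satisfying $(*_0)$. We first work on $\{r<-\e\}$, with
$\delta=-r-\e$ and Bergman projection $P_\e$.

Let $f\in W^s(\C^n)$ have compactly supported Fourier transform, and let
$f=\sum_{j\ge0}f_j$ be its Littlewood--Paley decomposition. Fix an integer
$m>s$. The function
$$
G=\Big(\sum_j\sum_{k\le m}4^{j(s-k)}|\nabla^kf_j|^2\Big)^{1/2}
$$
satisfies $\|G\|_{L^2}\le C\|f\|_{W^s}$. Put $F=\sum_j\chi(2^j\delta)f_j$.
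Summing geometric series, we find
$$
|f-F|\le C\delta^sG,\qquad\sum_{k\le m}|\nabla^kF|\le C'\delta^{s-m}G .
$$
Applying \eqref{eq:Bell2} to $F$ gives
$|\int f\bar g|\le C'\|f\|_{W^s}\|g\|_{2s}$ for $g\in\Oi$. This bounds
$N_s^*(P_\e f)$. By \eqref{eq:basic1}, $N_s(P_\e f)\le C'\|f\|_{W^s}$ uniformly
in $\e$.

Extend $K^\e(\cdot,w)$ by zero. The reproducing property gives
\begin{equation}\label{eq:L2}
\|K^\e(\cdot,w)-K_\Omega(\cdot,w)\|^2_{L^2(\Omega)}=K^\e(w)-K_\Omega(w).
\end{equation}
Hence $P_\e f\to Pf$ locally uniformly. Fatou's lemma gives
$N_s(Pf)\le C'\|f\|_{W^s}$ on $\Omega$, with $N_s$ defined by the same formula.
For holomorphic functions on a smoothly bounded domain, $N_s$ is equivalent to
the norm of $W^s(\Omega)$ (\cite[Theorem 4.2]{JK} and Hardy's inequality). The
theorem follows by density and extension.
\end{proof}

\section{Proof of Theorem \ref{th:worm}}

Put $s_0=\eta/(1-\eta)<1/2$ and $\mu=\pi/(2s_0)$. Let $\phi\ge0$ be a smooth
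even convex function with zero set $[-\mu,\mu]$. The worm domain
$$
W=\{|z_1-e^{ix}|^2<1-\phi(x)\},\qquad x=\log|z_2|^2,
$$
is smoothly bounded and pseudoconvex \cite{DFworm}. By \cite{Liu},
$\eta(W)=\pi/(2\mu+\pi)=\eta$. In this section constants may depend on $W$.

We first pass to one variable. Let $\zeta=\xi+iy$ be the branch of $\log z_1$ on
$W$ with $|y-x|<\pi/2$. In the coordinates $(\zeta,z_2)$, $W$ is given by
$$
|y-x|<\pi/2,\qquad e^\xi+e^{-\xi}\phi(x)-2\cos(y-x)<0 .
$$
The last function is even and convex in $(x,y)$, and positive when
$|y-x|=\pi/2$. Hence $W=\{\zeta\in D,\ x_-(\zeta)<x<x_+(\zeta)\}$, where $x_\pm$
are smooth and
$$
D=\{\xi<\log2,\ |y|<b(\xi)\}
$$
with $b$ bounded. In particular $D$ is simply connected. The Levi condition says
that $x_-$ and $-x_+$ are subharmonic. Put $m=x_+-x_-\le\pi$ on $D$ and $m=0$
elsewhere. Then $-\log m$ is subharmonic on $D$. As $\xi\to-\infty$, we have
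$b(\xi)\to B:=\mu+\pi/2$ and, uniformly in $y$,
$$
m(\xi+iy)\to m_0(y):=({\bf 1}_{[-\mu,\mu]}*{\bf 1}_{[-\pi/2,\pi/2]})(y).
$$

Let $H$ be the Bergman space in $L^2(D,m)$. Let $\Pi$ be the orthogonal
projection onto it and $k_a$ its reproducing kernel at $a\in D$. The $L^2$
holomorphic functions on $W$ with $f(z_1,e^{i\theta}z_2)=e^{-i\theta}f(z)$ are
exactly the functions $F(\zeta)/(z_1z_2)$ with $F\in H$, and
$\int_W|f|^2=\pi\|F\|^2$. Therefore
\begin{equation}\label{eq:mode}
\frac1{2\pi}\int_0^{2\pi}e^{i\theta}K_W((z_1,e^{i\theta}z_2),w)\,d\theta
=\frac{k_{\zeta(w)}(\zeta)}{\pi z_1z_2\ov{w_1w_2}} .
\end{equation}

For real $s$ define $\Tp_sF=\Pi(e^{2isy}F)$ on $H$. If $s\ge0$, then
$e^{s\zeta}$ is bounded on $D$ and
$\langle\Tp_sF,e^{2s\zeta}F\rangle=\|e^{s\zeta}F\|^2$. So $\Tp_s$ is injective.

Define $H^0$ and $\Tp^0_s$ in the same way for the strip $\{|y|<B\}$ and the
weight $m_0$. By the Paley--Wiener theorem, $H^0$ consists of the functions
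$F=\int_{\mathbb R} e^{i\lambda\zeta}\hat F(\lambda)d\lambda$ with
$\|F\|^2=2\pi\int|\hat F|^2M<\infty$, where
$$
M(\lambda)=\int e^{-2\lambda y}m_0(y)\,dy=\frac{\sinh(2\mu\lambda)\sinh(\pi\lambda)}{\lambda^2}.
$$
The operator $\Tp_s^0$ multiplies $\hat F$ by $M(\lambda-is)/M(\lambda)$. The
modulus of this multiplier tends to $1$ at infinity. It vanishes at $\lambda=0$
if $s=s_0$, and has no real zero if $s_0<s<2s_0$. Thus $\Tp^0_{s_0}$ is not
bounded below, while $\Tp_s^0$ is bounded below for $s_0<s<2s_0$.

\begin{lemma}\label{lm:Toeplitz}
The operator $\Tp_s$ is bounded below for $s_0<s<2s_0$, but not for $s=s_0$.
\end{lemma}

\begin{proof}
Let ${\mathcal E}$ be the dense set of $G\in H^0$ with $\hat G\in C_0^\infty$.
These functions are entire and decay rapidly in horizontal strips. Suppose
$F_k\in H$, $\|F_k\|\le1$, and $a_k\to-\infty$ are real. A subsequence of
$F_k(\cdot+a_k)$ converges locally uniformly on the strip to some $F\in H^0$
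with $\|F\|\le1$. Then $(F_k\sqrt m)(\cdot+a_k)\to F\sqrt{m_0}$ weakly in
$L^2(\C)$. So for $G\in{\mathcal E}$, $G_k=G(\cdot-a_k)$ and real $s$,
\begin{equation}\label{eq:limit}
\|G_k\|\to\|G\|,\qquad\langle\Tp_sF_k,G_k\rangle\to\langle\Tp_s^0F,G\rangle .
\end{equation}
Given $G$, choose unit vectors $F_k$ with
$\langle F_k,\Tp_{s_0}G_k\rangle=\|\Tp_{s_0}G_k\|$. Since $\Tp_{s}^*=\Tp_{-s}$,
\eqref{eq:limit} gives $\limsup\|\Tp_{s_0}G_k\|\le\|\Tp^0_{s_0}G\|$. Hence
$\Tp_{s_0}$ is not bounded below.

Now let $s_0<s<2s_0$, and suppose that $\|F_k\|=1$ and $\Tp_sF_k\to0$. By
injectivity $F_k\to0$ weakly, hence locally uniformly on $D$.

We first locate the mass of $F_k$. Let $\Psi$ be a Riemann map of $D$, and put
$\psi=-\log(1-|\Psi|^2)$. Then $\psi_{\zeta\bar\zeta}\ge|\psi_\zeta|^2$. By
Koebe's theorem $\psi_{\zeta\bar\zeta}\ge(4d)^{-2}$, where $d$ is the boundary
distance of $D$. As $-\log m$ is subharmonic, the Donnelly--Fefferman estimate
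(\cite{DoF}; see also \cite{BC}) gives, for smooth $u\in L^2(D,m)$,
$$
\|u-\Pi u\|^2\le C\int_D\frac{|u_{\bar\zeta}|^2}{\psi_{\zeta\bar\zeta}}\,m
\le C\|d\cdot u_{\bar\zeta}\|^2 .
$$
With $u=e^{2isy}F_k$ we get $1\le\|\Tp_sF_k\|+C\|d\cdot F_k\|$. Since $d$ is
bounded, a fixed part of the mass of $F_k$ lies in $\{d\ge d_0\}$ for some
$d_0>0$. The sets $\{d\ge d_0,\ \xi\ge-R\}$ are compact in $D$. So there are
$c>0$, $B'<B$ and $R_k\to\infty$ such that, for large $k$,
$$
\int_{E_k}|F_k|^2m\ge c,\qquad E_k=\{\xi<-R_k,\ |y|\le B'\}.
$$

Next we localize in $\xi$. For small $\kappa>0$ and real $a$ let
$q_a=1/\cosh(\kappa(\zeta-a))$. On $D$ we have
$|q_a|\asymp e^{-\kappa|\xi-a|}$ and $|q_a-\bar q_a|\le C\kappa|q_a|$, with
constants independent of $\kappa$ and $a$. Put $v_k=e^{2isy}F_k-\Tp_sF_k$. Then
$\|v_k\|\le1$ and $v_k\perp H$, so $\bar q_av_k\perp H$. Hence
$$
\|\Tp_s(q_aF_k)\|=\|q_a\Tp_sF_k+\Pi((q_a-\bar q_a)v_k)\|
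\le\|q_a\Tp_sF_k\|+C\kappa\|q_av_k\| .
$$
Let $k$ be so large that $\|\Tp_sF_k\|\le\kappa$, and consider the inequality
$$
\|q_aF_k\|^2+\kappa^{-2}\|\Tp_s(q_aF_k)\|^2
\le C_1\int_{E_k\cap\{|\xi-a|\le1/\kappa\}}|q_aF_k|^2m .
$$
Integrated over $a\in{\mathbb R}$, the left side is at most $C/\kappa$ and the
right side is at least $C_1c/(C\kappa)$. So for a large $C_1$, independent of
$\kappa$ and $k$, the inequality holds at some $a=a_k$. Necessarily
$a_k\le-R_k+1/\kappa$. Apply \eqref{eq:limit} to $q_{a_k}F_k/\|q_{a_k}F_k\|$. The
limit $F\in H^0$ satisfies $\|F\|^2\ge1/C_1$ and
$\|\Tp_s^0F\|^2\le C_1\kappa^2$. For small $\kappa$ this is impossible, because
$\Tp^0_s$ is bounded below.
\end{proof}

\begin{proposition}\label{prop:worm}
If $s_0<s<2s_0$, then $k_a\in e^{s\zeta}H$ for at most countably many $a\in D$.
\end{proposition}

\begin{proof}
Suppose $k_a=e^{s\zeta}F$ with $F\in H$. For $G\in e^{s\zeta}H$,
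$$
\langle\Tp_sF,G\rangle=\langle k_a,e^{-s\zeta}G\rangle=e^{-s\bar a}\langle k_a,G\rangle .
$$
Such $G$ are dense in $H$, as one sees by multiplying by $e^{-\kappa\zeta^2}$
and letting $\kappa\to0$. So $k_a$ lies in the range of $\Tp_s$. If this happens
for uncountably many $a$, the range is dense. Then $\Tp_s$ is invertible by
Lemma \ref{lm:Toeplitz}.

Pairing with elements of $H$ and using $e^{2isy}e^{s\bar\zeta}=e^{s\zeta}$, we
then find, for $v\in L^2(D,m)$ and $F\in H$,
$$
\Pi(e^{s\zeta}v)=e^{s\zeta}\,\Tp_s^{-1}\Pi(e^{2isy}v),\qquad
e^{s_0\zeta}F=\Pi(e^{s_0\bar\zeta}\,\Tp_{s_0}F).
$$
By the first identity, $\Pi$ is bounded on $L^2(D,e^{-2s\xi}m)$. By
interpolation with $L^2(D,m)$, it is bounded on $L^2(D,e^{-2s_0\xi}m)$. The
second identity now gives $\|F\|\le C\|\Tp_{s_0}F\|$, contrary to Lemma
\ref{lm:Toeplitz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:worm}]
Let $r$ be a smooth defining function of $W$ with a positive exponent. For small
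$\kappa>0$, the domains $\Omega_t=\{r<-\kappa t\}$, $0\le t<1$, form a smooth
pseudoconvex family. Apply Proposition \ref{prop:worm} to a sequence decreasing
to $s_0$. We obtain $w\in W$ such that $k_{\zeta(w)}\notin e^{s\zeta}H$ for all
$s>s_0$.

Suppose $K_t(w)-K_0(w)=O(t^\beta)$ with $\beta>2s_0$. By \eqref{eq:L2},
$$
\int_{W\setminus\Omega_t}|K_W(\cdot,w)|^2=O(t^\beta).
$$
Hence $K_W(\cdot,w)\in L^2(W,|r|^{-2s})$ for $s_0<s<\beta/2$. Since
$|r|\le C|z_1|$ on $W$, this function also lies in $L^2(W,|z_1|^{-2s})$, and so
does its average \eqref{eq:mode}. This means that $k_{\zeta(w)}\in e^{s\zeta}H$,
a contradiction.
\end{proof}

We have not closed the gap between Theorems \ref{th:smooth} and \ref{th:worm}.

\begin{problem}
Does Theorem \ref{th:smooth} hold for all $\beta<2\eta/(1-\eta)$?
\end{problem}

\end{document}
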